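\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{re}[thm]{Remark}
\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\sO}{\mathsf{O}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\sR}{\mathsf{R}}

\title{Crystal graphs, $a$-values and the triangular shape of the spin decomposition matrices of symmetric groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that, in every odd characteristic $p$, the decomposition matrix of the
spin representations of the symmetric group, taken up to association, is
triangular with explicit powers of $2$ on the diagonal. This was known for $p=3$
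and $p=5$. The rows are ordered by an $a$-value, and the strict partitions on the
diagonal realize the basic crystal of type $A^{(2)}_{p-1}$.
\end{abstract}

\section{Introduction}

The spin representations of the symmetric group $\mathfrak{S}_n$ were introduced
by Schur \cite{S}. They are the representations of a double cover
$\widetilde{\mathfrak{S}}_n$ on which the central involution acts by $-1$.
Equivalently, they are the modules over the superalgebra $\mathcal{T}_n$ given by:
\begin{itemize}
\item odd generators $t_1,\dots,t_{n-1}$,
\item relations $t_i^2=1$, $(t_it_{i+1})^3=1$ and $t_it_j=-t_jt_i$ for $|i-j|>1$.
\end{itemize}
Over $\mathbb{C}$, the simple supermodules $S(\lambda)$ are indexed by the strict
partitions $\lambda$ of $n$. Fix an odd prime $p=2\ell+1$. Let $\Irr_n$ be the set
of simple supermodules over an algebraically closed field of characteristic $p$,
and let $d_{\lambda,D}$ be the multiplicity of $D\in\Irr_n$ in a reduction of
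$S(\lambda)$ modulo $p$.

By a basic theorem of James \cite{Ja}, the decomposition matrix of
$\mathfrak{S}_n$ is unitriangular, with the $p$-regular partitions on the
diagonal. Bessenrodt, Morris and Olsson asked for a spin analogue: a class of
strict partitions which labels $\Irr_n$ and makes $(d_{\lambda,D})$ triangular.
They solved this problem for $p=3$ in \cite{BMO}, where the diagonal entries are
powers of $2$. Andrews, Bessenrodt and Olsson \cite{ABO} solved it for $p=5$. We
refer to \cite{Be} for a survey. To our knowledge, it has remained open for every
$p\geq 7$.

The following results come closest. Leclerc and Thibon \cite{LT} related spin
characters to the basic module of type $A^{(2)}_{p-1}$, and Brundan and Kleshchev
\cite{BKh} identified the simple supermodules with its crystal $B(\Lambda_0)$.
Their labels, the restricted $p$-strict partitions, may have repeated parts, so
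that they need not index rows of the decomposition matrix. The regularization
theorem of \cite{BKr} finds a leading composition factor in each row, but it does
not say that each simple supermodule leads some row. Tsuchioka and Watanabe
\cite{TW} realized $B(\Lambda_0)$ on a set of strict partitions for all $p$, and
so extended the partition identities behind \cite{BMO} and \cite{ABO}. Brunat and
Gramain \cite{BG} constructed basic sets, without triangularity. The
decomposition matrices themselves are known in special blocks, such as those of
weight one \cite{Mu} and the RoCK blocks of abelian defect \cite{FKM}.

In this paper we solve the problem for all $p$. Our guide is an idea of Jacon
\cite{Jc} on Ariki-Koike algebras. One crystal has several realizations, and each
of them should come with its own $a$-value on the ordinary characters, such that
the label of a simple module is the term of least $a$-value in its projective
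cover. We therefore look for a new realization and a new $a$-value together.

For a strict partition $\lambda$, for $m\geq1$ and for $0\leq i\leq\ell$, put
$$\gamma_m(i)=i-\#\{\textrm{parts of $\lambda$ in }[mp-i,mp+i]\}.$$
With $\phi(y)=y(2y+1)$, set
$$a_1(\lambda)=-\sum_{r}\sum_{k=1}^{\lambda_r}\Big\lfloor\frac{k+\ell}{p}\Big\rfloor,
\qquad
a_2(\lambda)=\sum_{m\geq1}\sum_{i=0}^{\ell}\big(\phi(i)-\phi(\gamma_m(i))\big).$$
The \emph{$a$-value} of $\lambda$ is $a(\lambda)=(a_1(\lambda),a_2(\lambda))$, an
element of $\mathbb{Z}^2$ with the lexicographic order. We also put
$$J(\lambda)=\#\{\textrm{parts divisible by }p\}
+2\,\#\{(m,i)\ |\ \gamma_m(i-1)=0,\ \gamma_m(i)=-1\},$$
and we let $\varepsilon(\lambda)\in\{0,1\}$ be the parity of the number of even
parts of $\lambda$. Our result is the following (see Theorem \ref{main}).

\medskip\noindent
{\bf Main Theorem.} {\it Let $p$ be any odd prime. For every $D\in\Irr_n$ there is
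a strict partition $\lambda_D$ of $n$ such that:
\begin{itemize}
\item $d_{\lambda_D,D}=2^{\lfloor (J(\lambda_D)+\varepsilon(\lambda_D))/2\rfloor}$,
\item $a(\mu)>a(\lambda_D)$ for every $\mu\neq\lambda_D$ with $d_{\mu,D}\neq0$.
\end{itemize}
The partitions $\lambda_D$ are pairwise distinct, so that the decomposition matrix
is triangular. They are the nested partitions of Definition \ref{nested}, and
$\lambda_D$ is given explicitly by the vertex of $B(\Lambda_0)$ attached to $D$.}
\medskip

For $p=3$ we recover the labels of \cite{BMO}. For larger $p$ the $a$-value cannot
be replaced in this statement by the dominance order (Example \ref{ex7}).

The proof in \cite{Jc} analyses the bar involution of a $q$-deformed Fock space.
The $q$-deformed Fock space of \cite{LT} involves partitions which are not strict,
so we use monomials in the Chevalley generators instead, as in \cite{LLT} and
\cite{Jp}. They come from ladders whose slope differs, for $p>3$, from that of
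\cite{LT} and \cite{BKr}; for ordinary partitions, ladders of varying slopes are
studied in \cite{F}. Our model of the crystal is a variant of the path model on
which \cite{TW} is based. We have not checked whether our set of strict partitions
coincides with theirs, and we do not use their results.

Sections 2 and 3 collect the known facts that we need about spin representations
and about the crystal. Section 4 is devoted to the proof and ends with two
examples.

\section{Decomposition matrices for the double covers}

Our reference for this section is \cite[Chapters 12 and 22]{K}. Supermodules are
taken up to isomorphisms which need not be even. A simple
$\mathcal{T}_n$-supermodule $X$ has an endomorphism algebra of dimension
$2^{\varepsilon(X)}$, with $\varepsilon(X)\in\{0,1\}$. If $\varepsilon(X)=0$, it
is an irreducible $\widetilde{\mathfrak{S}}_n$-module. If $\varepsilon(X)=1$, it
is the sum of two \emph{associate} irreducible modules, which are exchanged by
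tensoring with the sign. Thus the simple supermodules correspond to the
irreducible spin representations up to association, both over $\mathbb{C}$ and in
characteristic $p$. We have $\varepsilon(S(\lambda))=\varepsilon(\lambda)$.

Let $\mathcal{F}$ be the real vector space with a basis $\ket{\lambda}$ indexed by
all strict partitions. We record the column of $D\in\Irr_n$ in the decomposition
matrix as the vector
\begin{equation}\label{Pi}
\Pi(D)=\sum_{\lambda}2^{(\varepsilon(D)-\varepsilon(\lambda))/2}\,d_{\lambda,D}\,\ket{\lambda}.
\end{equation}
Identify $\ket{\lambda}$ with $2^{-\varepsilon(\lambda)/2}[S(\lambda)]$. By Brauer
reciprocity, $2^{\varepsilon(D)/2}\Pi(D)$ is then the class of the lift of the
projective cover of $D$.

The nodes of $\lambda$ are the pairs $(r,k)$ with $1\leq k\leq\lambda_r$, and $k$
is called the \emph{column} of the node. Let $I=\{0,\dots,\ell\}$. The residue
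$\res(k)$ of a column $k$, and of its nodes, is the element $i\in I$ such that
$k\equiv i+1$ or $k\equiv -i$ modulo $p$. So the residues of the successive
columns are
$$0,1,\dots,\ell-1,\ell,\ell-1,\dots,1,0,\ 0,1,\dots$$
Two supermodules $S(\lambda)$ and $S(\mu)$ lie in the same superblock if and only
if $\lambda$ and $\mu$ have the same multiset of residues \cite{H,MY}.

\section{The Fock space and the basic crystal}

\subsection{Induction of projective characters}

For $k\geq1$, let $\psi_k$ be the operator on $\mathcal{F}$ which adds a node in
column $k$. It replaces the part $k-1$ by $k$, or adjoins the part $1$ if $k=1$.
It gives $0$ when this is impossible or when the result is not strict. Put
$$f_i=\sum_{\res(k)=i}c_k\psi_k,\qquad
c_k=\begin{cases}\sqrt2&\textrm{if }\res(k)=0\textrm{ and }k>1,\\
1&\textrm{otherwise.}\end{cases}$$
By the branching rule for spin characters, induction from $\mathcal{T}_n$ to
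$\mathcal{T}_{n+1}$ acts on $\mathcal{F}$ as $f_0+\sqrt2(f_1+\dots+f_\ell)$.
Induction and projection onto a superblock preserve projective supermodules. This
gives the following classical fact.

\begin{prop}[Morris-Yaseen \cite{MY}]\label{ind}
Each vector $f_{i_n}\cdots f_{i_1}\ket{\emptyset}$ is a linear combination of the
$\Pi(D)$, $D\in\Irr_n$, with nonnegative coefficients.
\end{prop}

A \emph{stage} is a pair $(t,i)$ with $t\geq1$, $i\in I$ and $t\equiv i+1$ modulo
$2$. Stages are ordered lexicographically. Let $x=(x_{t,i})$ be a finitely
supported family of nonnegative integers indexed by the stages, and let $|x|$ be
its sum. We put $x_{t,i}=0$ if $(t,i)$ is not a stage. Writing $f^{(y)}=f^y/y!$,
we define the \emph{monomial vector}
$$Y(x)=\Big(\prod_{(t,i)}f_i^{(x_{t,i})}\Big)\ket{\emptyset},$$
where the earlier stages act first.

\subsection{The crystal and the theorem of Brundan and Kleshchev}

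Let $(c_{ij})_{i,j\in I}$, with $c_{ij}=\langle h_i,\alpha_j\rangle$, be the
Cartan matrix of type $A_{2\ell}^{(2)}$. We have $c_{ii}=2$, and $c_{ij}=0$ for
$|i-j|>1$. The remaining entries are $-1$, except that
$c_{01}=c_{\ell-1,\ell}=-2$ if $\ell>1$, and $c_{01}=-4$ if $\ell=1$. Put
$$\sigma_{t,i}(x)=x_{t,i}+\sum_{t'>t}\sum_j c_{ij}x_{t',j},\qquad
\sigma^{(i)}(x)=-\delta_{i,0}+\sum_{t',j}c_{ij}x_{t',j}.$$

\begin{thm}[Kashiwara \cite{Ka}, Nakashima \cite{N}]\label{poly}
The crystal $B(\Lambda_0)$ can be identified with a set of families $x$ as above,
in such a way that the highest weight element is the zero family and
$\tilde f_i$ acts as follows. It kills $x$ unless the maximum of
$\sigma_{t,i}(x)$ over the stages $(t,i)$ exceeds $\sigma^{(i)}(x)$. In that case
it adds $1$ to $x_{t,i}$, for the least $t$ attaining the maximum.
\end{thm}

We make this identification from now on. Suppose that $\tilde f_i$ increases
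$x_{t,i}$. Then $\sigma_{t-2,i}(x)<\sigma_{t,i}(x)$ if $t>2$, and
$\sigma^{(i)}(x)<\sigma_{t,i}(x)$ if $t\leq2$. In both cases this reads
\begin{equation}\label{ineq}
x_{t-2,i}+x_{t,i}+\sum_{j\neq i}c_{ij}x_{t-1,j}<\delta_{i,0}\,\delta_{t,1}.
\end{equation}

\begin{thm}[Brundan-Kleshchev \cite{BKh}, {\cite[Part II]{K}}]\label{BK}\
\begin{enumerate}
\item The modular branching graph on $\bigsqcup_n\Irr_n$ is isomorphic to
$B(\Lambda_0)$. The simple supermodule $D(x)$ attached to $x$ lies in
$\Irr_{|x|}$.
\item For $x\in B(\Lambda_0)$, the coefficients of the $\Pi(D)$ in $Y(x)$ are
integers, and that of $\Pi(D(x))$ is $1$.
\end{enumerate}
\end{thm}

The second part is the usual property of extremal words, and we recall how it is
read from these references. There $D$ is viewed as a simple supermodule over the
affine Sergeev superalgebra. With our powers of $\sqrt2$, the coefficient of
$\Pi(D)$ in $f_{i_n}\cdots f_{i_1}\ket{\emptyset}$ is the multiplicity of the word
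$i_1\cdots i_n$ in the formal character of $D$, and the divided powers preserve
the lattice spanned by the $\Pi(D)$. The coordinates of $x$ are the exponents
obtained by applying to $D(x)$ the largest possible power of $\tilde e_i^{\,*}$,
stage after stage. Finally, if $y$ is maximal such that some word of a simple
supermodule begins with $i^y$, then deleting this prefix from its character leaves
$y!$ times the character of its image under $(\tilde e_i^{\,*})^y$. Hence the word
of $Y(x)$ has multiplicity $\prod x_{t,i}!$ in $D(x)$.

For the triangularity itself, we shall only use the value of $|\Irr_n|$ given by
the first part.

\section{Triangularity of the spin decomposition matrices}

\subsection{Folded diagrams}

Put $b(k)=k-\lfloor(k-1)/p\rfloor$. This function is weakly increasing, and for
$i\in I$ we have
$$b(mp+1+i)=2\ell m+1+i\quad(m\geq0),\qquad b(mp-i)=2\ell m+1-i\quad(m\geq1).$$
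In particular $b(k)\equiv\res(k)+1$ modulo $2$. The \emph{stage of the node}
$(r,k)$ is defined to be $(b(k)+2r-2,\res(k))$.

Let $N:\mathbb{Z}_{>0}\to\mathbb{Z}_{\geq0}$ be finitely supported. We regard it
as the set of nodes $(r,k)$ with $1\leq r\leq N(k)$, and write $|N|$ for their
number. Let $x_{t,i}(N)$ be the number of its nodes of stage $(t,i)$. The
\emph{profile} of $N$ is $H=b+2N$. A column $k$ of residue $i$ contains a node of
$N$ of stage $(t,i)$ if and only if $b(k)\leq t<H(k)$.

We cut the profile into \emph{strands}, which are functions on $I$:
$$H_m^+(i)=H(mp+1+i)\quad(m\geq0),\qquad H_m^-(i)=H(mp-i)\quad(m\geq1).$$
Note that $H^+_{m-1}(\ell)=H^-_m(\ell)$. The strands of $b$ are written
$b_m^{\pm}$.

\begin{df}
We say that $N$ is a \emph{folded diagram} if:
\begin{itemize}
\item[(F1)] on each strand, consecutive values differ by $\pm1$;
\item[(F2)] $H_0^+\leq H_1^-\leq H_1^+\leq H_2^-\leq\cdots$ pointwise;
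\item[(F3)] for each $m\geq1$, the strands $H_m^-$ and $H_m^+$ agree at some point.
\end{itemize}
\end{df}

Condition (F2) says that $H$ is weakly increasing along the columns of any fixed
residue. The empty diagram is folded. In general a folded diagram is not the
diagram of a partition: for $p=3$, an example is $N=(1,1,0,1,0,0,\dots)$.

\begin{prop}\label{cover}
Every element of $B(\Lambda_0)$ is of the form $x(N)$ for a folded diagram $N$.
\end{prop}

\begin{proof}
Let $N$ be folded and suppose that $\tilde f_i$ increases the coordinate $(t,i)$
of $x=x(N)$. It suffices to add to $N$ a node of stage $(t,i)$ so that the result
is folded.

Call \emph{neighbours} of a column the adjacent columns of a different residue. A
column of residue $0$ has only one, which we count twice. With this convention, a
column of residue $j\neq i$ occurs $-c_{ij}$ times as a neighbour of columns of
residue $i$. A column $k$ is a \emph{valley} if $H$ takes the value $H(k)+1$ at
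both neighbours, and a \emph{peak} if it takes the value $H(k)-1$ at both.

For a column $k$ of residue $i$ with neighbours $k',k''$, put
$$q_H(k)=[H(k)>t-2]+[H(k)>t]-[H(k')>t-1]-[H(k'')>t-1],$$
where a bracket is $1$ if its content is true and $0$ otherwise. By (F1), $q_H(k)$
is $1$ for a peak with $H(k)=t$, is $-1$ for a valley with $H(k)=t$, and is $0$ in
all other cases. The left-hand side of \eqref{ineq} equals
$\sum_k q_H(k)-\sum_k q_b(k)$. The peaks of $b$ are the columns $mp$ with
$m\geq1$, its valleys are the columns $mp+1$ with $m\geq0$, and $b(mp)=b(mp+1)$.
So $\sum_k q_b(k)=-\delta_{i,0}\delta_{t,1}$. Therefore \eqref{ineq} says that the
set
$$X=\{k\ |\ \res(k)=i,\ H(k)=t\}$$
contains more valleys than peaks.

By (F2), an element of $X$ which follows a valley of $X$ is a valley, and one
which precedes a peak of $X$ is a peak. Hence $k=\max X$ is a valley. Add a node
to this column. It has stage $(t,i)$, and (F1) and (F2) still hold.

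Suppose that (F3) now fails for some $m$. Then $k=mp+1+i$, and $i$ was the only
point where $H_m^-$ and $H_m^+$ agreed. It follows that $H_m^-(j)=t-1$ for
$j=i\pm1$ in $I$. So $mp-i\in X$ is a peak; when $i=\ell$ we also use
$H^+_{m-1}(\ell-1)\leq H_m^-(\ell-1)$. As $mp-i$ is the last column of residue $i$
before $k$, the column $k$ is the only valley of $X$. This is a contradiction.
\end{proof}

For a stage $s$, let $N_{<s}$ and $N_{\leq s}$ consist of the nodes of $N$ of
stage $<s$ and $\leq s$ respectively.

\begin{lem}\label{trunc}
Let $N$ be folded and let $s=(t,i)$ be a stage.
\begin{enumerate}
\item The diagrams $N_{<s}$ and $N_{\leq s}$ are folded.
\item Let $m\geq1$. Suppose that $N$ has a node of stage $s$ in column $mp-i$ but
none in column $mp+1+i$. Then $i\neq0$, and the strand $H_m^+$ of $N_{<s}$ is
increasing on $\{i-1,i,i+1\}\cap I$.
\end{enumerate}
\end{lem}

\begin{proof}
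Let $\tau(j)$ be the least $t'$ such that $(t',j)$ is a stage $\geq s$.
Consecutive values of $\tau$ differ by $\pm1$. If $H$ is the profile of $N$, the
strands of $N_{<s}$ are
$$G_m^\pm=\max\big(b_m^\pm,\min(H_m^\pm,\tau)\big).$$
At a given point all these functions have the same parity, so (F1) holds, and (F2)
is clear.

For (F3), let $H_m^-(r)=H_m^+(r)$. Then $H_m^-(r)\geq b_m^+(r)$, and hence
$H_m^-\geq b_m^+$ on $[0,r]$, since $b_m^+$ rises at every step. If
$\tau(r)\geq b_m^+(r)$, then $G_m^-(r)=G_m^+(r)$. If $\tau(0)\leq b_m^+(0)$, then
$G_m^-(0)=G_m^+(0)$. Otherwise $\tau-b_m^+$, which is even and has steps $0$ or
$-2$, vanishes at some $j<r$. Then $G_m^-(j)=G_m^+(j)=\tau(j)$. Thus $N_{<s}$ is
folded. Applying this to the next stage gives the result for $N_{\leq s}$.

Under the hypothesis of the second part we have
$b_m^-(i)\leq t<H_m^-(i)\leq H_m^+(i)$, which forces $b_m^+(i)\geq t+2$. Hence
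$i\neq0$. Moreover $b_m^+\geq\tau$ on $\{i-1,i,i+1\}\cap I$, so that $G_m^+=b_m^+$
there.
\end{proof}

\subsection{Nested partitions and $a$-values}

Put $w(k)=\lfloor(k+\ell)/p\rfloor$. The \emph{$m$-th window} is the set of
$k\geq1$ with $w(k)=m$. It is $[1,\ell]$ for $m=0$ and $[mp-\ell,mp+\ell]$ for
$m\geq1$. From now on we write $\ket{\lambda}$ as the square-free monomial
$\prod_r v_{\lambda_r}$ in commuting variables $v_1,v_2,\dots$

Let $N$ be a folded diagram. For $1\leq i\leq\ell$, the $i$-th step of a strand is
its value at $i$ minus its value at $i-1$. For $m\geq1$ we define a word $W_m$ of
length $\ell$, whose $i$-th letter is given by the table
$$\begin{array}{c|cccc}
\textrm{letter}&\sO&\sC&\sL&\sR\\ \hline
i\textrm{-th step of }H_m^+&+1&-1&+1&-1\\
i\textrm{-th step of }H_m^-&-1&+1&+1&-1
\end{array}$$
The word $W_0$ has the letter $\sR$ where $H_0^+$ falls and $\sO$ where it rises.

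We match the letters $\sO$ and $\sC$ of $W_m$ as opening and closing brackets. The
gap $g_m=(H_m^+-H_m^-)/2$ goes up by one at $\sO$, goes down by one at $\sC$, and
is unchanged at $\sL$ and $\sR$. Its minimum is $0$. Hence
\begin{equation}\label{gap}
J_m:=g_m(0)\ \textrm{ is the number of unmatched letters $\sC$ in }W_m.
\end{equation}
Let $u_1>\dots>u_{J_m}$ be their positions, and put $u_{J_m+1}=0$. When $m$ is
fixed we write
$$z_j=v_{mp+j},\qquad \omega_0=z_0,\qquad\omega_j=z_{-j}z_j\quad(1\leq j\leq\ell).$$
We define
$$P_m=2^{J_m/2}\prod_{W_m(j)=\sL}z_{-j}\prod_{W_m(j)=\sR}z_j
\prod_{(\alpha,\beta)}(\omega_\alpha+\omega_\beta)
\prod_{2\leq 2h\leq J_m+1}\omega_{u_{2h}},$$
where $(\alpha,\beta)$, with $\alpha<\beta$, runs over the matched pairs. Let
$P_0$ be the product of the $v_j$ such that $W_0(j)=\sR$. For large $m$ we have
$W_m=\sO^\ell$ and $P_m=1$, so we can put
$$P(N)=\prod_{m\geq0}P_m\in\mathcal{F}.$$
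The factors $P_m$ lie in exterior powers of the natural module of
$\mathfrak{so}_{p}$. They should be compared with the monomial canonical bases of
these modules found by Lecouvey \cite{Le}.

We now attach words to a strict partition $\lambda$. Put $W_0(i)=\sR$ if $i$ is a
part, and $W_0(i)=\sO$ otherwise. For $m\geq1$ and $1\leq i\leq\ell$, there are
two cases.
\begin{itemize}
\item Exactly one of $mp-i$ and $mp+i$ is a part. Then $W_m(i)$ is $\sL$ if this
part is $mp-i$, and $\sR$ if it is $mp+i$.
\item Both or neither are parts. Then $W_m(i)$ is $\sO$ if
$\gamma_m(i)>\gamma_m(i-1)\geq0$ or $\gamma_m(i)<\gamma_m(i-1)<0$, and it is $\sC$
otherwise.
\end{itemize}

\begin{df}\label{nested}
A strict partition is \emph{nested} if:
\begin{itemize}
\item[(N1)] it has at most $\ell$ parts in each window;
\item[(N2)] for all $m\geq1$ and $0\leq j<\ell$, we have
$$\#\{i>j\ |\ W_{m-1}(i)\in\{\sR,\sC\}\}+\#\{i>j\ |\ W_m(i)\in\{\sL,\sC\}\}\leq\ell-j.$$
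\end{itemize}
\end{df}

For $p=3$ these conditions say that the parts differ by at least $3$, and that
multiples of $3$ differ by at least $6$. These are the Schur regular partitions
used in \cite{BMO}.

\begin{prop}\label{top}
Let $N$ be a folded diagram. Among the strict partitions occurring in $P(N)$,
exactly one has the least value of $a_2$. Call it $\lambda(N)$. Its coefficient is
$2^{J(\lambda(N))/2}$, and it has the same words as $N$. The map
$N\mapsto\lambda(N)$ is a bijection from the folded diagrams to the nested
partitions.
\end{prop}

\begin{proof}
The function $a_2$ is a sum over the windows $m\geq1$, so we first fix such an
$m$. Call the intervals $[u_{2h},u_{2h-1})$, with $2\leq 2h\leq J_m+1$,
\emph{marked}. They are disjoint, and each unmatched $\sC$ is an endpoint of
exactly one of them. For a matched pair, the interval $[\alpha,\beta)$ either lies
in a marked interval or meets none. The unmatched letters $\sO$ come after all the
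marked intervals.

A monomial of $P_m$ is obtained by choosing $\omega_\alpha$ or $\omega_\beta$ for
each matched pair. Its function $\gamma_m$ is the sum of the following
contributions:
\begin{itemize}
\item $-1$ on each marked interval;
\item $+1$ on $[\alpha,\ell]$, for each unmatched $\sO$ in position $\alpha$;
\item for each matched pair, $+1$ on $[\alpha,\beta)$ if $\omega_\beta$ is chosen,
and $-1$ on $[\alpha,\beta)$ if $\omega_\alpha$ is chosen.
\end{itemize}
Let $\rho(i)$ be the number of these intervals which contain $i$. Then
$|\gamma_m(i)|\leq\rho(i)$, and $\gamma_m(i)\neq\rho(i)$ if $i$ lies in a marked
interval.

Choose $\omega_\alpha$ for the pairs lying in marked intervals and $\omega_\beta$
for the others. This gives $\gamma_m=-\rho$ on the marked intervals and
$\gamma_m=\rho$ elsewhere. Now
$$\phi(0)<\phi(-1)<\phi(1)<\phi(-2)<\phi(2)<\cdots,$$
so this choice maximizes every $\phi(\gamma_m(i))$. It is the only such choice,
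because different choices give different functions $\gamma_m$. This proves the
first assertion.

For this choice, $\gamma_m$ passes from $0$ to $-1$ exactly at the nonzero
positions $u_{2h}$. At every other letter $\sC$ the function $|\gamma_m|$
decreases, and at every letter $\sO$ it increases. Hence $\lambda(N)$ has the same
words as $N$. There are $\lfloor J_m/2\rfloor$ steps from $0$ to $-1$, and $mp$ is
a part if and only if $J_m$ is odd. So $J(\lambda(N))=\sum_mJ_m$, which gives the
coefficient.

The above choice makes sense for any word of length $\ell$ in the four letters,
with $J_m$ defined as its number of unmatched letters $\sC$. It produces a subset
of the window with $\gamma_m(\ell)\geq0$, that is, with at most $\ell$ elements,
and the word can be recovered from this subset. There are $4^\ell$ words and
$4^\ell$ such subsets. So the strict partitions satisfying (N1) correspond
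bijectively to the sequences of words $(W_m)_{m\geq0}$ in which $W_0$ only involves
$\sO$ and $\sR$, and $W_m=\sO^\ell$ for large $m$.

Given such a sequence, there is a unique family of strands with these steps such
that $H_m^\pm=b_m^\pm$ for large $m$ and, for all $m\geq1$,
$$H_{m-1}^+(\ell)=H_m^-(\ell),\qquad \min(H_m^+-H_m^-)=0.$$
It satisfies $H\equiv b$ modulo $2$. We claim that $H\geq b$. We have
$$H_m^+(\ell)-H_m^-(\ell)\leq2\ell=b_m^+(\ell)-b_m^-(\ell),$$
so $H_m^+(\ell)\geq b_m^+(\ell)$ by descending induction on $m$. Hence
$H_m^+\geq b_m^+$. If $H_m^-(r)=H_m^+(r)$, then
$H_m^-(0)\geq b_m^+(r)-r=b_m^-(0)$, and hence $H_m^-\geq b_m^-$. So $H$ is the
profile of a diagram. This diagram is folded if and only if
$H_{m-1}^+(j)\leq H_m^-(j)$ for all $m$ and $j$. Computing both sides from their
common value at $\ell$, we obtain (N2).
\end{proof}

\subsection{Study of the monomial vectors}

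Put $a_1(N)=-\sum_kN(k)w(k)$. This part is devoted to the following statement.

\begin{prop}\label{lead}
Let $N$ be a folded diagram. Every strict partition $\lambda$ occurring in $P(N)$
has size $|N|$ and satisfies $a_1(\lambda)=a_1(N)$. Moreover,
$$Y(x(N))=P(N)+\textrm{a linear combination of vectors $\ket{\mu}$ with }
a_1(\mu)>a_1(N).$$
\end{prop}

Write $f_i=\sum_mf_{i,m}$, where $f_{i,m}$ collects the terms $c_k\psi_k$ with
$w(k)=m$. For a fixed $i$ these operators commute, since they involve disjoint
sets of variables. For a stage $s$, let $x_{s,m}$ be the number of nodes of $N$ of
stage $s$ whose column lies in the $m$-th window.

\begin{lem}\label{step}
For every stage $s=(t,i)$ we have
$$\prod_m f_{i,m}^{(x_{s,m})}\,P(N_{<s})=P(N_{\leq s}).$$
\end{lem}

\begin{proof}
Both diagrams are folded, by Lemma \ref{trunc}. In passing from the first to the
second, some strands are \emph{raised} at the point $i$, from $t$ to $t+2$. By
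(F1), a raised strand has the value $t+1$ at the points adjacent to $i$.

If $i<\ell$, the operator $f_{i,m}$ only involves the variables of the $m$-th
window. The operator $f_{\ell,m}=\psi_{mp-\ell}$ acts on two windows. It deletes
the last variable of window $m-1$, killing the monomials which lack it. It also
inserts the first variable of window $m$, killing the monomials which contain it.
These two operations correspond to raising $H_{m-1}^+$ and $H_m^-$ at $\ell$. We
may therefore check the identity one window at a time.

For $m=0$, raising $H_0^+$ at $i$ inserts $v_1$ in $P_0$ if $i=0$, replaces $v_i$
by $v_{i+1}$ if $0<i<\ell$, and deletes $v_\ell$ if $i=\ell$, as required. Now let
$m\geq1$, and suppose that at least one of $H_m^\pm$ is raised.

\smallskip
\emph{Case $0<i<\ell$.} The operator $f=f_{i,m}$ is the sum of the moves
$z_{-i-1}\mapsto z_{-i}$ and $z_i\mapsto z_{i+1}$. The table lists all possible
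changes of the letters in positions $i$ and $i+1$. When only $H_m^-$ is raised, we
use the second part of Lemma \ref{trunc}.
$$\begin{array}{c|c|l}
\textrm{raised}&\textrm{letters}&\textrm{action}\\ \hline
\textrm{both}&\sR\sL\to\sL\sR&f^{(2)}(z_iz_{-i-1})=z_{-i}z_{i+1}\\
H_m^+&\sR\sL\to\sO\sC&f(z_iz_{-i-1})=\omega_i+\omega_{i+1}\\
H_m^+&\sR\sO\to\sO\sR&f(z_i)=z_{i+1},\quad f(z_i\omega_{i+1})=\omega_iz_{i+1}\\
H_m^+&\sC\sL\to\sL\sC&f(z_{-i-1})=z_{-i},\quad f(\omega_iz_{-i-1})=z_{-i}\omega_{i+1}\\
H_m^-&\sO\sL\to\sL\sO&\textrm{as in the previous line}\\
H_m^+&\sC\sO\to\sL\sR&f(\omega_i)=f(\omega_{i+1})=z_{-i}z_{i+1},\quad
f(1)=f(\omega_i\omega_{i+1})=0
\end{array}$$
In the first line the brackets do not change. In the second a matched pair is
created. In the next three a bracket moves by one position, and its $\omega$ moves
with it. In these five cases $P_m$ changes as required.

In the last line two brackets disappear. Since $g_m(0)$ is unchanged, \eqref{gap}
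shows that at least one of them was matched. Omitting the new factor
$z_{-i}z_{i+1}$, we have three possibilities.
\begin{itemize}
\item Both were matched, in pairs $(\alpha,i)$ and $(i+1,\beta)$. Then
$(\omega_\alpha+\omega_i)(\omega_{i+1}+\omega_\beta)$ is sent to
$\omega_\alpha+\omega_\beta$, and $(\alpha,\beta)$ is a matched pair of the new
word.
\item Only $(\alpha,i)$ was matched. Then $\omega_\alpha+\omega_i$ is sent to $1$,
and $\alpha$ becomes the position of an unmatched $\sO$.
\item Only $(i+1,\beta)$ was matched. Then $\omega_{i+1}+\omega_\beta$ is sent to
$1$, and $\omega_i(\omega_{i+1}+\omega_\beta)$ is sent to $\omega_\beta$. In the
new word, $\beta$ replaces $i$ in the list $u_1,\dots,u_{J_m}$.
\end{itemize}
Each of these agrees with the definition of $P_m$.

\smallskip
\emph{Case $i=0$.} The operator $f=f_{0,m}$ is $\sqrt2$ times the sum of the moves
$z_{-1}\mapsto z_0$ and $z_0\mapsto z_1$. By Lemma \ref{trunc}, the strand $H_m^+$
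is raised. Let $J$ be the old value of $J_m$. If $H_m^-$ is raised too, then
$J_m=0$ before and after, the first letter changes from $\sL$ to $\sR$, and
$f^{(2)}(z_{-1})=z_1$.

Otherwise $J_m$ becomes $J+1$, and there are two possibilities.
\begin{itemize}
\item The first letter changes from $\sL$ to $\sC$, so that the new $u_{J+1}$ is
$1$. For even $J$ we use $f(z_{-1})=\sqrt2\,\omega_0$. For odd $J$ we use
$f(z_{-1}\omega_0)=\sqrt2\,\omega_1$.
\item The first letter changes from $\sO$ to $\sR$. By \eqref{gap} it belonged to
a matched pair $(1,\beta)$, and the new $u_{J+1}$ is $\beta$. For even $J$ we use
$f(\omega_1+\omega_\beta)=\sqrt2\,z_1\omega_0$. For odd $J$ we use
$f(\omega_0(\omega_1+\omega_\beta))=\sqrt2\,z_1\omega_\beta$.
\end{itemize}

\smallskip
\emph{Case $i=\ell$.} Only the last letter changes.
\begin{itemize}
\item Both strands are raised. Then $\sR$ becomes $\sL$, and $z_\ell$ is replaced
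by $z_{-\ell}$.
\item Only $H_m^-$ is raised. By Lemma \ref{trunc}, the last letter is $\sO$. It
is unmatched, it becomes $\sL$, and $z_{-\ell}$ is inserted.
\item Only $H_m^+$ is raised, and $\sR$ becomes an unmatched $\sO$. Then $z_\ell$
is deleted.
\item Only $H_m^+$ is raised, and $\sC$ becomes $\sL$. By \eqref{gap} this $\sC$
belonged to a matched pair $(\alpha,\ell)$. Deleting $z_\ell$ sends
$\omega_\alpha+\omega_\ell$ to $z_{-\ell}$, and $\alpha$ becomes the position of
an unmatched $\sO$.\qedhere
\end{itemize}
\end{proof}

\begin{proof}[Proof of Proposition \ref{lead}]
Put $x=x(N)$. The vector $Y(x)$ is a sum over chains of strict partitions, which
grow one node at a time and receive $x_s$ nodes of residue $i$ during the stage
$s=(t,i)$. We make two observations about such a chain.

First, a node added during the stage $s$ has its column in the finite set
$$K_s=\{k\ |\ \res(k)=i,\ b(k)\leq t\}.$$
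This follows by induction on the column $k$, starting from $b(1)=1$. Indeed the
node $(r,k-1)$ is added before $(r,k)$. If their residues are equal, then
$b(k)=b(k-1)$. If not, then $b(k)=b(k-1)+1$ and the residues have opposite
parities, so the two nodes are added at different values of $t$.

Second, the nodes added during one stage lie in distinct columns. Otherwise two
nodes $(r,k)$ and $(r+1,k)$ are added during this stage. Since the partitions are
strict, the node $(r,k+1)$ is added between them, and so is $(r+1,k-1)$ if $k>1$.
But three consecutive columns never have the same residue, and neither do the
columns $1$ and $2$.

On the other hand, (F2) shows that the nodes of $N$ of stage $s$ lie in the $x_s$
\emph{largest} columns of $K_s$. As $w$ is weakly increasing, the sum of $w(k)$
over the nodes added by the chain during the stage $s$ is at most
$\sum_m m\,x_{s,m}$. Equality holds if and only if the chain adds $x_{s,m}$ nodes
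in the $m$-th window, for every $m$.

Summing over the stages, we find that the end $\mu$ of the chain satisfies
$a_1(\mu)\geq a_1(N)$. Since
$$f_i^{(x_s)}=\sum_{\sum y_m=x_s}\ \prod_mf_{i,m}^{(y_m)},$$
the chains for which equality holds contribute the vector obtained from
$\ket{\emptyset}$ by applying $\prod_mf_{i,m}^{(x_{s,m})}$ at each stage. By Lemma
\ref{step}, this vector is $P(N)$.
\end{proof}

\subsection{Consequences}

Propositions \ref{top} and \ref{lead} give, for every folded diagram $N$,
\begin{equation}\label{tri}
Y(x(N))=2^{J(\lambda(N))/2}\,\ket{\lambda(N)}
+\sum_{a(\mu)>a(\lambda(N))}y_\mu\ket{\mu}
\end{equation}
with real coefficients $y_\mu$, and $|\lambda(N)|=|N|$. We can now pass to the
decomposition matrices.

\begin{thm}\label{main}
The map $N\mapsto x(N)$ is a bijection from the folded diagrams to
$B(\Lambda_0)$. For a nested partition $\lambda=\lambda(N)$, put
$D^\lambda=D(x(N))$. Then $\lambda\mapsto D^\lambda$ is a bijection from the
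nested partitions of $n$ to $\Irr_n$, and:
\begin{itemize}
\item $d_{\lambda,D^\lambda}=2^{\lfloor(J(\lambda)+\varepsilon(\lambda))/2\rfloor}$,
\item $a(\mu)>a(\lambda)$ for every strict partition $\mu\neq\lambda$ with
$d_{\mu,D^\lambda}\neq0$.
\end{itemize}
\end{thm}

\begin{proof}
Let $\mathcal{N}_n$ be the set of folded diagrams with $n$ nodes, and let
$N\in\mathcal{N}_n$. By Proposition \ref{ind}, $Y(x(N))$ is a nonnegative
combination of the vectors $\Pi(D)$, and these have nonnegative coordinates. So
\eqref{tri} shows that, for some $D_N\in\Irr_n$, the vector $\Pi(D_N)$ contains
$\ket{\lambda(N)}$ and all its other terms have a larger $a$-value. In particular
$D_N$ determines $\lambda(N)$, and hence $N$. Together with Theorem \ref{BK}(1)
and Proposition \ref{cover}, this gives
$$|\mathcal{N}_n|\leq|\Irr_n|=\#\{x\in B(\Lambda_0)\ |\ |x|=n\}\leq|\mathcal{N}_n|.$$
Therefore $N\mapsto D_N$ and $N\mapsto x(N)$ are both bijections, and the
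decomposition matrix is triangular.

It remains to identify $D_N$ and to compute the diagonal. Define a permutation
$N\mapsto N'$ of $\mathcal{N}_n$ by $D(x(N))=D_{N'}$. By Theorem \ref{BK}(2), the
vector $\Pi(D_{N'})$ occurs in $Y(x(N))$. By \eqref{tri}, either $N'=N$ or
$a(\lambda(N'))>a(\lambda(N))$. A permutation of a finite set with this property
is the identity. Hence $D_N=D^\lambda$ for $\lambda=\lambda(N)$, and
$\Pi(D^\lambda)$ has coefficient $1$ in $Y(x(N))$.

Any other $\Pi(D^\nu)$ occurring in $Y(x(N))$ has $a(\nu)>a(\lambda)$, so it does
not contain $\ket{\lambda}$. Comparing \eqref{Pi} with \eqref{tri}, we obtain
$$d_{\lambda,D^\lambda}=2^{(J(\lambda)+\varepsilon(\lambda)-\varepsilon(D^\lambda))/2}.$$
This number is an integer and $\varepsilon(D^\lambda)\in\{0,1\}$, whence the
formula.
\end{proof}

\begin{re}
In terms of the group $\widetilde{\mathfrak{S}}_n$, keep the spin characters
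labelled by nested partitions and order them by $a$-value. Then the spin
decomposition matrix becomes block triangular. Each diagonal block is nonzero; its
rows are one character or two associate characters, and likewise for its columns.
We make no claim on whether another choice of rows could give smaller diagonal
entries.
\end{re}

\begin{ex}
Let $p=5$ and $n=10$. Apart from $(7,2,1)$ and $(6,3,1)$, which are nested and
have defect zero, the strict partitions of $10$ form one superblock. Five of them
are nested. The columns below are the five corresponding vectors $Y(x(N))$, and
each row is preceded by its $a$-value.
$$\begin{array}{lc|ccccc}
(10)&(-11,9)&\sqrt2&.&.&.&.\\
(9,1)&(-9,10)&1&1&.&.&.\\
(8,2)&(-7,7)&.&1&1&.&.\\
(7,3)&(-6,10)&.&1&1&1&.\\
(6,4)&(-6,12)&2&1&.&1&2\\ \hline
(5,4,1)&(-5,11)&\sqrt2&.&.&\sqrt2&\sqrt2\\
(5,3,2)&(-4,12)&.&.&.&\sqrt2&\sqrt2\\
(4,3,2,1)&(-3,13)&.&.&.&.&1
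\end{array}$$
For instance, $(6,4)$ has $W_1=\sC\sC$ and $J=2$. Its folded diagram is
$N=(2,2,2,1,0,2,1,0,\dots)$, and the last column is
$f_0f_1f_2f_0f_1^{(2)}f_2f_0f_1f_0\ket{\emptyset}$.
\end{ex}

\begin{ex}\label{ex7}
Let $p=7$ and $n=21$. The partitions $\lambda=(8,7,6)$ and $\mu=(9,7,5)$ are
nested, with words $W_1=\sO\sC\sC$ and $W_1=\sC\sC\sC$ respectively. If
$\lambda=\lambda(N)$, then
$$P(N)=\sqrt2\,\ket{\lambda}+\sqrt2\,\ket{\mu}.$$
By Proposition \ref{lead} and Theorem \ref{main}, the term $\sqrt2\,\ket{\mu}$ of
$Y(x(N))$ can only come from $\Pi(D^\lambda)$ or $\Pi(D^\mu)$. As $J(\mu)=3$, the
coefficient of $\ket{\mu}$ in $\Pi(D^\mu)$ is $2\sqrt2$. By the integrality in
Theorem \ref{BK}(2), the vector $\Pi(D^\mu)$ does not occur in $Y(x(N))$. Thus
$D^\lambda$ is a composition factor of the reduction of $S(\mu)$, although $\mu$
strictly dominates $\lambda$.
\end{ex}

\end{document}
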